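# Optimal Phase Transitions for Tractable Sparse Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard guarantees for tractable sparse approximation algorithms cover a small part of the phase diagram, and they require the sparse solution to be unique. We show that, with a suitable measurement matrix, sparse approximation is tractable and stable throughout the diagram. Let $k$ be the sparsity, $n$ the number of measurements and $N$ the signal length. For every integer $L\ge1$ and all limits $n/N\to\delta\in(0,1)$ and $k/n\to\rho<L/(L+1)$, we construct a matrix and a polynomial-time algorithm with the following property. Given any data and any noise level, the algorithm returns at most $L$ vectors, and every $k$-sparse vector consistent with the data lies within a constant multiple of the noise level of one of them. The constant does not depend on the problem size. For $\rho>L/(L+1)$ this is impossible for any matrix and any decoder. In particular, $n=(1+\epsilon)k$ measurements suffice to approximate the best $k$-term residual within a constant factor for every right-hand side.

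## 1. Introduction

Compressed sensing rests on the premise that a signal with few significant components can be reconstructed from correspondingly few linear measurements. Write $\chi^N(k)$ for the set of vectors in $\mathbb R^N$ with at most $k$ nonzero entries. Given an $n\times N$ matrix $A$ with $n<N$ and data $y\in\mathbb R^n$, the underlying computational problem is

$$\min_{x\in\chi^N(k)}\|y-Ax\|_2. \tag{1}$$

For general $A$ this is NP-hard [23]. One therefore asks for which matrices and which sizes it can be solved quickly and stably. We work in the proportional regime $n/N\to\delta$, $k/n\to\rho$, where the answer is a region of the square $(\delta,\rho)\in(0,1)^2$.

Blanchard, Cartis, Tanner and Thompson [7] computed such regions for CoSaMP, Subspace Pursuit and Iterative Hard Thresholding (IHT) with Gaussian matrices. Below their curves, $l$ iterations recover *every* $x\in\chi^N(k)$ from $y=Ax+e$ with

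$$\|x-\hat x\|_2\le C\big(\mu^l\|x\|_2+\|e\|_2\big), \tag{2}$$

where $C$ and $\mu<1$ do not depend on the problem size. The best of the three curves requires $n\ge907k$. The polytope analysis of $\ell_1$-regularization requires at least $5.9k$ measurements [7, 12]. All of these curves tend to zero as $\delta\to0$, and for $\ell_1$-regularization no choice of matrix prevents this [14].

Two other approaches reach larger $\rho$, and each gives up part of (2). Reed–Solomon decoding recovers every $k$-sparse vector from $2k$ exact measurements [2], and algebraic list decoding has also been applied to exact data [24]. However, the Vandermonde matrices involved have exponentially ill-conditioned submatrices [22]. Spatial coupling reaches every $\rho<1$ and tolerates noise [13, 20], but the signal must be independent of the matrix and have a known empirical distribution.

Beyond $\rho=1/2$ there is a further obstacle: every matrix maps some pair of distinct $k$-sparse vectors to the same point. Problem (1) nevertheless remains meaningful up to $\rho=1$. Abo Khamis, Gilbert, Ngo and Rudra [1] proposed asking for a list of solutions when uniqueness fails, and proved combinatorial bounds on its size. We know of no earlier tractable algorithm in this range with a guarantee for all signals and a stability constant independent of the problem size.

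Our main result provides such an algorithm, with the best possible list size. For a noise level $e_0>0$, let

$$\mathcal S(y,e_0):=\{x\in\chi^N(k):\|y-Ax\|_2\le e_0\}.$$

**Theorem 1.** *Fix an integer $L\ge1$, $\delta\in(0,1)$ and $0<\rho<L/(L+1)$. There are a constant $\xi=\xi(\delta,\rho,L)$, an ensemble of $n\times N$ matrices $A$ and an algorithm for which the following holds with probability $1-e^{-\Omega(n)}$, as $(k,n,N)\to\infty$ with $n/N\to\delta$ and $k/n\to\rho$.*

*The matrix satisfies $\|A\|_2\le1$. For every $y\in\mathbb R^n$ and every $e_0>0$, the algorithm returns a set $\mathcal X\subset\chi^N(k)$ with $|\mathcal X|\le L$ and*

$$\min_{\hat x\in\mathcal X}\|x-\hat x\|_2\le\xi e_0\qquad\text{for all }x\in\mathcal S(y,e_0). \tag{3}$$

*It performs $O(\log(2+\|y\|_2/e_0))$ iterations, each costing $O(N^3)$ operations.*

The converse is the real form of the generalized Singleton bound [25].

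**Proposition 2.** *Let $n<N$ and $k\ge\lceil L(n+1)/(L+1)\rceil$. For every $n\times N$ matrix $A$, some system $Ax=y$ has $L+1$ distinct solutions in $\chi^N(k)$. Hence no $\xi$ and no decoder with lists of size $L$ can satisfy (3) for all $y$ and $e_0$.*

Thus the phase transition for lists of size $L$ is exactly $L/(L+1)$ at every $\delta$. Requiring stability and polynomial time does not lower it.

**Corollary 3.** *Let $(\delta,\rho)\in(0,1)^2$ and $L>\rho/(1-\rho)$, and let $A$ satisfy the conclusion of Theorem 1.*

*(i) For every $y$ and $l$, one can compute in time polynomial in $N$ and $l$ a vector $\hat x\in\chi^N(k)$ with*
$$\|y-A\hat x\|_2\le(1+\xi)\Big(2\min_{x\in\chi^N(k)}\|y-Ax\|_2+2^{-l}\|y\|_2\Big).$$

*(ii) Every system $Ax=y$ has at most $L$ solutions in $\chi^N(k)$. Each nonzero solution $x$ is found exactly with $O(\log(2/\nu_{\min}(x)))$ iterations, where $\nu_{\min}(x)=\min_{x_i\ne0}|x_i|/\|x\|_2$.*

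*(iii) If $\rho<1/2$ and $L=1$, the vector in (i) satisfies (2) with $\mu=1/2$, for all $x\in\chi^N(k)$ and all $e$.*

*(iv) Given $f+x+g$ with $f\in\ker A$, $x\in\chi^N(k)$ and $\|g\|_2\le e_0$, one can compute at most $L$ vectors, one of which is within $(1+\xi)e_0$ of $f$.*

Part (iv) concerns the real decoding problem of Candès and Tao [10]. It gives real codes of rate $1-\delta$ that are stably list decodable from any fraction of gross errors below $\delta$.

Several of our tools have precedents. Over finite fields, efficient list decoding up to capacity is known for folded Reed–Solomon codes [16], expander codes [19] and, recently, Reed–Solomon codes over prime fields [18]. Those results have no counterpart of the dense noise $e$. From coding theory we borrow the combination of constant-size codes with expanders [4], and the selection of global solutions from local lists by expansion [3, 19]. Heavy-tailed weights, which let one term dominate a measurement, were used by Li and Zhang [21] to recover a fixed signal. Lemma 9 is a version of the threshold-rank bounds in [5, 6]. The proof of Theorem 7 makes a partition argument of Chen and Zhang [11] robust to noise.

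Section 2 describes the matrix and a procedure that halves the error of an estimate. Section 3 controls the list size and gives the complete algorithm. Section 4 discusses the results, and the proofs are in the Appendix.

We write $[m]=\{1,\dots,m\}$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_F$ the Frobenius norm. The hard thresholding operator $H_k$ keeps $k$ entries of largest magnitude. Costs are counted in real arithmetic, with a symmetric eigendecomposition of order $N$ charged $O(N^3)$. Implied constants depend only on $\delta,\rho,L$.

## 2. The Measurement Matrix and the Halving Step

Until the proof of Theorem 1 we assume

$$N=md,\qquad \delta N\le n\le N,\qquad k\le\rho\delta N, \tag{4}$$

where $m$ is a large perfect square and $d$ is a constant. A vector $x\in\mathbb R^N$ is divided into blocks $x_v\in\mathbb R^d$, $v\in[m]$.

The matrix has three parts. The first, $A_1$, has nearly all the rows and yields a short list of candidates for most blocks. The second, $A_2$, selects from these lists. The third, $A_3$, corrects the few coordinates that remain wrong.

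### 2.1 Parameters

We use two standard facts.

**(F1)** For each $\varepsilon\in(0,1)$ there is $\theta_0>0$ with the following property. Let $A_3$ be $\lfloor\varepsilon N\rfloor\times N$ with i.i.d. $\mathcal N(0,1/\lfloor\varepsilon N\rfloor)$ entries. With probability $1-e^{-\Omega(N)}$, we have $\|A_3\|\le3\varepsilon^{-1/2}$, and the restricted isometry constant of order $3\lfloor\theta_0N\rfloor$ is at most $1/6$ [15, Chapter 9]. We assume this event from now on. For any $f\in\chi^N(\lfloor\theta_0N\rfloor)$ and any $e$, $q$ iterations of IHT with unit step on the data $A_3f+e$ then return $\hat f$ with

$$\|f-\hat f\|\le2^{-q}\|f\|+5\|e\|; \tag{5}$$

see [8] or [7, Theorem 7].

**(F2)** Call permutations $\pi_1,\dots,\pi_D$ of $[m]$ *$\lambda$-mixing* if the symmetric, doubly stochastic matrix
$$Q_{vv'}=D^{-2}\,\#\{(i,j):\pi_j\pi_i^{-1}v=v'\}$$
satisfies $\|Q-m^{-1}\mathbf 1\mathbf 1^T\|\le\lambda$. For each $\lambda>0$ there are arbitrarily large $D$ for which such permutations exist for every perfect square $m$. One may take a power of the Margulis–Gabber–Galil graph [17, Section 8].

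The order in which the constants are chosen matters, and is as follows.

1. Set $\eta=(1-\rho)/12$, $\varepsilon=\eta\delta$ and $\alpha=1-\eta$.
2. Set $\omega=\lceil1/\varepsilon\rceil$, $\iota=1/(1000\omega^2)$ and $J=\lceil2/\iota^2\rceil$. With $\theta_0$ from (F1), set $\theta=\min\{\varepsilon/6,\ \iota^2\theta_04^{-J}\}$.
3. Take $(\varepsilon\sqrt\theta/9)$-mixing permutations $\pi_1,\dots,\pi_D$ with $D\ge2/\varepsilon$ and matrix $Q$. Write $v_{ij}=\pi_j\pi_i^{-1}v$ and set $\beta=\theta/(4D^2)$.
4. Set $\nu_t=\alpha^t/\varepsilon$, and let $T$ be the least integer with $\nu_T\le1/4$. Then $T\ge1$, and $\nu_t\ge1/5$ for $0\le t\le T$.
5. A *profile* $(s,\sigma)$ consists of positive multiples $s$ and $\sigma_{ij}$ of $\varepsilon$, for $i\ne j$ in $[D]$, such that
$$s\le2,\qquad\sum_{i\ne j}\sigma_{ij}\le(1-8\eta)\delta D^2.$$
Let $P$ be the number of profiles and $L_0=\lceil3/(\eta\varepsilon)\rceil$. Define $L^{(0)}=1$, $L^{(t+1)}=1+L_0P(L^{(t)})^{D^2}$ and $L_*=L^{(T)}$.
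6. Set $\kappa=\omega L_*$. Take $(\theta^2/(2\kappa^2))$-mixing permutations $\pi'_1,\dots,\pi'_{D'}$ with matrix $Q'$.

None of these constants depends on $d$.

### 2.2 Block Lists

Measuring each block separately fails, because the nonzeros may be concentrated in a few blocks. Instead we share every measurement among $D$ blocks, with weights of very different sizes. The weights are chosen so that a block whose error is of size $s^q$ dominates a number of measurements roughly proportional to $s$. A block with many nonzeros can then obtain the equations it needs by working at a lower precision.

**Lemma 4.** *Let $d$ be sufficiently large and $b=\lfloor(1-3\eta)\delta d\rfloor$. There are weights $w_{pi}>0$ and vectors $G_{pi}\in\mathbb R^d$, for $p\in[b]$ and $i\in[D]$, and a number $\gamma_0>0$, with the following property. For a profile $(s,\sigma)$, put*
$$I(s,\sigma)=\{(p,i):w_{pj}\sigma_{ij}\le\alpha^2s\,w_{pi}\text{ for all }j\ne i\}.$$
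*Let $\Delta>0$, and let $X\subset\mathbb R^d$ consist of vectors with at most $(s-\varepsilon)d$ nonzeros. Suppose that all distinct $\zeta,\zeta'\in X$ satisfy*
$$\|\zeta-\zeta'\|_\infty\ge\Delta,\qquad\max_{(p,i)\in I(s,\sigma)}|\langle G_{pi},\zeta-\zeta'\rangle|\le\gamma_0\Delta.$$
*Then $|X|\le L_0$.*

Fix such a $d$ that is divisible by $\omega(D')^\omega$. Then choose an integer $q$, and define $c$, so that

$$2D\alpha^q\le\gamma_0,\qquad2^{-q}\sqrt{d/\beta}\le\iota,\qquad c=\min\Big\{\iota,\ \big(\tfrac{\varepsilon}{5}\min_{p,i}w_{pi}\big)^q\Big\}. \tag{6}$$

The first part of the matrix is

$$(A_1x)_{g,p}=\sum_{j=1}^Dw_{pj}^q\langle G_{pj},x_{\pi_jg}\rangle,\qquad g\in[m],\ p\in[b].$$

**Algorithm 1 (Block Lists)**

**Input:** data $y^{(1)}$, an estimate $u\in\mathbb R^N$, a radius $R>0$.

**Output:** a list $\mathcal L_v=\mathcal L_v^T\subset\mathbb R^d$ for each block $v$.

**Initialization:** Set $r=R/\sqrt{\beta m}$ and $\mathcal L_v^0=\{u_v\}$.

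**Iteration:** For $t=0,\dots,T-1$ and each $v$, start from $\mathcal L_v^{t+1}=\{u_v\}$. For each profile $(s,\sigma)$ and each choice of $z_{ij}\in\mathcal L^t_{v_{ij}}$, $i\ne j$, do the following.

1. Let $Y$ be the set of $\zeta\in\mathbb R^d$ with at most $(s-\varepsilon)d$ nonzeros such that, for all $p$ and $i$,
$$\Big|y^{(1)}_{\pi_i^{-1}v,\,p}-w_{pi}^q\langle G_{pi},\zeta\rangle-\sum_{j\ne i}w_{pj}^q\langle G_{pj},z_{ij}\rangle\Big|\le Dr\max_{j\ne i}(\nu_tw_{pj}\sigma_{ij})^q. \tag{7}$$
2. Add to $\mathcal L_v^{t+1}$ a maximal subset of $Y$ whose points are more than $r(\nu_{t+1}s)^q$ apart in $\ell_\infty$.

**Theorem 5.** *On every input, Algorithm 1 takes $O(N)$ operations and returns lists of size at most $L_*$. Suppose that $x\in\chi^N(k)$, $\|x-u\|\le R$ and $\|y^{(1)}-A_1x\|\le cR$. Then, for all but at most $\theta m$ blocks $v$, some $\zeta\in\mathcal L_v$ satisfies $\|x_v-\zeta\|_\infty\le\iota R/\sqrt N$.*

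### 2.3 Selection and Hard Thresholding

There are exponentially many ways to choose one candidate from each list. The matrix $A_2$ reduces this to a bounded number.

Index the coordinates of a block by $(a,p)\in[\omega]\times[d/\omega]$. Give each $p$ a label $(i_1(p),\dots,i_\omega(p))\in[D']^\omega$, using every label equally often. Define

$$(A_2x)_{g,p}=\sum_{a=1}^\omega x_{\pi'_{i_a(p)}g}(a,p),\qquad g\in[m],\ p\in[d/\omega].$$

This is a zero–one matrix with $\omega$ ones in each row and a single one in each column.

Together, $A_1,A_2,A_3$ have at most $(1-3\eta)\delta N+2\varepsilon N\le n$ rows. Stack them and append zero rows to obtain an $n\times N$ matrix $A_0$. The corresponding parts of $y\in\mathbb R^n$ are $y^{(1)},y^{(2)},y^{(3)}$. We write $\operatorname{clip}_\tau$ for entrywise projection onto $[-\tau,\tau]$.

**Algorithm 2 (Halving Step)**

**Input:** $y$, $u$, $R$.

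**Output:** a set of vectors in $\chi^N(k)$.

**Initialization:** Run Algorithm 1 on $(y^{(1)},u,R)$.

**Iteration:** For each $\tau=2^jR/\sqrt{\theta_0N}$, $j\in[J]$, do the following.

1. Form the block diagonal $N\times L_*m$ matrix $Z$ whose $v$th block has columns $\operatorname{clip}_\tau(\zeta-u_v)$, $\zeta\in\mathcal L_v$, padded with zero columns. Set $\bar y=\operatorname{clip}_{\omega\tau}(y^{(2)}-A_2u)$.
2. Let $\Pi$ be the spectral projector of $M=(\tau^2d)^{-1}Z^T(A_2^TA_2-I)Z$ for the eigenvalues below $-\theta$.
3. Take a grid that forms a $\sqrt{\theta m/\kappa}$-net of the ball of radius $\sqrt m$ in the range of $\Pi$. For each grid point $a_0$, compute the minimizer $\hat a$ of
$$F(a)=\|A_2Za-\bar y\|^2+\tau^2d\big(\theta\|a\|^2+\kappa\|\Pi a-a_0\|^2\big).$$
4. For each $\hat a$, set $z=u+Z\hat a$. Obtain $\hat f$ from $q$ iterations of IHT on $y^{(3)}-A_3z$, as in (F1), and output $H_k(z+\hat f)$.

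**Theorem 6.** *On every input, Algorithm 2 returns $O(1)$ vectors in $O(N^3)$ operations. If $x\in\chi^N(k)$, $\|x-u\|\le R$ and $\|y-A_0x\|\le cR$, then one of them is within $R/2$ of $x$.*

## 3. Phase Transitions for Perturbed Matrices

Repeating Algorithm 2 multiplies the number of candidates at each step. To prune them we need a bound on the number of well-separated approximate solutions.

**Definition 1.** A matrix $M$ has the *$(k,L,\gamma)$ list property* if, for every $\Delta>0$, each set $X$ of $k$-sparse vectors with pairwise distances at least $\Delta$ and $\operatorname{diam}(MX)\le\gamma\Delta$ has at most $L$ elements.

For $L=1$ this is a lower restricted isometry bound of order $2k$. For any $L$, applying it to $\{0,h,\dots,Lh\}$ gives

$$\|Mh\|\ge(\gamma/L)\|h\|\qquad\text{for all }h\in\chi^N(k). \tag{8}$$

A Gaussian perturbation of any bounded matrix has this property up to the threshold of Proposition 2.

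**Theorem 7.** *For every integer $L\ge1$ and all $\vartheta>0$ and $K\ge1$, there is $\gamma>0$ such that the following holds for large $N$. Suppose that $n\le KN$ and $(L+1)k\le Ln-\vartheta N$. Let $M_0$ be an $n\times N$ matrix with $\|M_0\|\le K$, and let $\Gamma$ have i.i.d. $\mathcal N(0,1/N)$ entries. Then $M_0+\Gamma$ has the $(k,L,\gamma)$ list property with probability at least $1-e^{-N}$.*

Up to normalization, our measurement matrix is

$$A=A_0+\tfrac c6\,\Gamma,$$

with $\Gamma$ independent of $A_0$. Both summands are known to the decoder.

The matrices $A_1$ and $A_2$ have bounded entries and boundedly many nonzeros in each row and column. Also $\|\Gamma\|\le3$ with probability at least $1-e^{-N/2}$. Hence $\|A_0\|,\|A\|\le K_1$ for a constant $K_1\ge1$. Now apply Theorem 7 to $6A/c$, conditionally on $A_0$, with $\vartheta=(L-(L+1)\rho)\delta$. With exponentially high probability, $A$ has the $(k,L,\gamma)$ list property for a constant $\gamma\le1$. Choose an integer $j_0$ with $2^{-j_0}\le\gamma/(16K_1)$.

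**Algorithm 3 (List Pursuit)**

**Input:** $y$, $e_0$.

**Output:** at most $L$ vectors in $\chi^N(k)$.

**Initialization:** Set $\mathcal X^0=\{0\}$ and $R_0=L(\|y\|+e_0)/\gamma$.

**Iteration:** For $l=0,1,\dots$, put $R_l=2^{-l}R_0$ and $R'=2^{-j_0}R_l$, and do the following.

1. If $e_0>cR'$, return $\mathcal X^l$.
2. Start from $\mathcal X^l$. For $R=R_l,R_l/2,\dots,2R'$ in turn, replace each current vector $u$ by the outputs of Algorithm 2 on $(y-\frac c6\Gamma u,\,u,\,R)$.
3. Discard every $u$ with $\|y-Au\|>2K_1R'$.
4. Let $\mathcal X^{l+1}$ be a maximal subset of the remaining vectors with pairwise distances greater than $R_l/4$.

We prove in Section A.5 that the matrix $A/K_1$ and Algorithm 3 satisfy Theorem 1.

## 4. Discussion and Conclusions

**Summary.** When the measurement matrix may be designed, the threshold for stable, polynomial-time sparse approximation coincides with the threshold imposed by linear algebra. It is $\rho=L/(L+1)$ for lists of size $L$, whatever the undersampling ratio. Every point of the open phase diagram is covered by some $L$.

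**Computational Cost.** Each iteration uses a bounded number of eigendecompositions and least-squares solves of order $O(N)$, together with exhaustive searches on blocks of constant size. The constants in the running time, and the stability factor $\xi$, are extremely large, and we have not tried to reduce them. Theorem 1 locates an asymptotic threshold. It does not supply a practical replacement for IHT or $\ell_1$-regularization.

**Comparison of Phase Transitions.** The constant of proportionality between $n$ and $k$ in Theorem 1 is any number above $1+1/L$. For $L=1$ the guarantee has the same form as in [7], with $2+\epsilon$ in place of $907$, or of $5.9$ for $\ell_1$-regularization. For large $L$ the sampling rate approaches that of spatial coupling [13]. Here, however, no prior is needed, and both signal and noise may be chosen with knowledge of the matrix. These comparisons are between different ensembles, and our results do not change the known curves for Gaussian matrices.

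**Future Improvements.** Theorem 7 with $M_0=0$ shows that Gaussian matrices have stable lists of optimal size, so for them only the algorithm is missing. It would be interesting to know whether it can exist. For designed matrices, the main remaining question is whether $\xi$ and the running time can be made polynomial in $1/\delta$.

## Appendix A. Proofs of Main Results

We begin with two technical lemmas. We then prove Theorem 7, which is needed for Lemma 4, and treat the three algorithms in order.

### A.1 Technical Lemmas

The first lemma says that a subspace with too few degrees of freedom cannot lie close to the kernel of a perturbed matrix.

**Lemma 8.** *For all integers $L,H\ge1$ and all $\vartheta'>0$ and $K\ge1$, there is $\mu>0$ such that the following holds for large $N$. Let $\vartheta'N\le n\le KN$ and $M=M_0+\Gamma$, with $M_0$ and $\Gamma$ as in Theorem 7. With probability at least $1-e^{-N}$, there do not exist $j\in[L]$, a matrix $V\in\mathbb R^{N\times j}$ with orthonormal columns and rows $V_\ell$, and subspaces $W_1,\dots,W_N\subset\mathbb R^j$, at most $H$ of them distinct, such that*
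$$\|MV\|_F\le\mu,\qquad\sum_\ell\operatorname{dist}(V_\ell,W_\ell)^2\le\mu^2,\qquad\sum_\ell\dim W_\ell\le j(n-\vartheta'N).$$

*Proof.* Here $C$ denotes constants that depend on $L,H,\vartheta',K$ but not on $\mu$. By Gaussian concentration, $\|M\|\le C$ with probability at least $1-e^{-2N}$.

Fix $j$. Choose a finite family of subspaces of $\mathbb R^j$ such that every subspace has a member of the same dimension whose orthogonal projector is within $\mu$ of its own. Replace each $W_\ell$ by such a member $W'_\ell$. At most $C_\mu H^N$ sequences $(W'_\ell)$ arise, where $C_\mu$ does not depend on $N$.

Projecting each row of $V$ onto $W'_\ell$ changes $V$ by at most $(1+\sqrt j)\mu$ in Frobenius norm. The result lies in the ball of radius $\sqrt j$ in $\bigoplus_\ell W'_\ell$. This ball has a $\mu$-net with at most $(C/\mu)^{j(n-\vartheta'N)}$ points. So some net point $V'$ satisfies $\|V-V'\|_F\le C\mu$ and $\|MV'\|_F\le C\mu$. For small $\mu$, its singular values are at least $1/2$.

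For a fixed $V'$ with such singular values, $MV'$ is a Gaussian vector in $\mathbb R^{nj}$ with covariance at least $I/(4N)$. Its density is therefore at most $(CN)^{nj/2}$. A ball of radius $C\mu$ has volume at most $(C\mu/\sqrt n)^{nj}$. Hence $\|MV'\|_F\le C\mu$ has probability at most $(C\mu)^{nj}$.

A union bound over $j$, the sequences and the net points gives $C_\mu C^N\mu^{\vartheta'N}$. This is at most $e^{-2N}$ if $\mu$ is small and $N$ is large. ∎

**Lemma 9.** *Let $Q$ be a symmetric, doubly stochastic $m\times m$ matrix with $\|Q-m^{-1}\mathbf 1\mathbf 1^T\|\le\lambda:=\theta^2/(2\kappa^2)$. Let $M$ be a symmetric block matrix with $\|M_{vv'}\|_F\le\kappa Q_{vv'}$. Then $M$ has at most $2\kappa^2/\theta^2$ eigenvalues below $-\theta$.*

*Proof.* Let the $j\ge1$ columns of $U$ be orthonormal eigenvectors for these eigenvalues, and let $U_v$ be the $v$th block of rows. Put $S_v=U_v^TU_v$ and $p_v=\operatorname{tr}S_v$. Then $\sum_vS_v=I_j$ and $\sum_vp_v=j$. We omit indices with $p_v=0$ from all sums.

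Since $\|U_vU_{v'}^T\|_F^2=\langle S_v,S_{v'}\rangle$, we have
$$j\theta\le|\operatorname{tr}U^TMU|\le\kappa\sum_{v,v'}Q_{vv'}\langle S_v,S_{v'}\rangle^{1/2}.$$
By Cauchy–Schwarz,
$$j^2\theta^2\le\kappa^2\Big(\sum_{v,v'}Q_{vv'}\sqrt{p_vp_{v'}}\Big)\Big(\sum_{v,v'}Q_{vv'}\frac{\langle S_v,S_{v'}\rangle}{\sqrt{p_vp_{v'}}}\Big).$$
The first bracket is at most $j$, because $\|Q\|\le1$. The second pairs $Q$ with a positive semidefinite matrix of trace at most $j$. It is therefore at most $\lambda j+\|Y\|_F^2/m$, where $Y=\sum_vS_v/\sqrt{p_v}$.

Using $\langle S_v,Y\rangle^2\le p_v\langle S_v,Y^2\rangle$, we get
$$\|Y\|_F^2=\sum_v\frac{\langle S_v,Y\rangle}{\sqrt{p_v}}\le\sum_v\langle S_v,Y^2\rangle^{1/2}\le\sqrt m\,\|Y\|_F.$$
Thus $\|Y\|_F^2\le m$, and $j\theta^2\le\kappa^2(\lambda j+1)=j\theta^2/2+\kappa^2$. ∎

### A.2 Proofs for the List Size

*Proof of Theorem 7.* Put $M=M_0+\Gamma$. Work on the event of Lemma 8 with $H=2^{L+1}$ and $\vartheta'=\vartheta/(2L)$.

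For $0<a\le1$ let $\Lambda(a)=(2L/a)^L$. Consider a triangular matrix of order at most $L$ whose columns have norm at most $1$ and whose diagonal entries have modulus at least $a/2$. Comparing its determinant with its largest singular value shows that its least singular value is at least $1/\Lambda(a)$. Set
$$a_0=\tfrac14,\qquad a_{t+1}=\min\Big\{\frac{a_t}4,\ \frac\mu{4L\Lambda(a_t)}\Big\},\qquad B=(L+1)2^{L+1},\qquad\gamma=a_{B+1}.$$

For a finite set $X\subset\mathbb R^N$, define
$$\operatorname{wt}(X)=\sum_{\ell=1}^N\big(\#\{x\in X:x_\ell=0\}-1\big)_+.$$
We claim that if $1\le|X|\le L+1$, the points of $X$ are at least $\Delta$ apart, and $\operatorname{diam}(MX)\le\gamma\Delta$, then

$$\operatorname{wt}(X)\le(|X|-1)(N-n+\vartheta'N). \tag{9}$$

The claim proves the theorem. Indeed, $L+1$ vectors that are $k$-sparse have weight at least $(L+1)(N-k)-N$. Then (9) gives $(L+1)k\ge Ln-\vartheta N/2$, contrary to the hypothesis.

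We prove (9) by induction on $|X|$. The case $|X|=1$ is trivial. Otherwise rescale so that $\operatorname{diam}X=1$, and hence $\operatorname{diam}(MX)\le\gamma$.

*Step 1: a partition.* There are at most $B$ distances from a point of $X$ to the affine hull of a subset of $X$. So one of the intervals $(a_{t+1},a_t]$, $0\le t\le B$, contains none of them. Call it $(a',a]$, and write $\Lambda=\Lambda(a)$.

Pick $x^0\in X$ and let $F_0=\{x^0\}$. As long as some $x^i\in X$ is farther than $a'$ from $F_{i-1}$, and hence farther than $a$, let $F_i$ be the affine hull of $F_{i-1}$ and $x^i$. The process stops at some $F_j$ with $1\le j\le L$.

Let $X_i$ be the set of points for which $i$ is the least index with $\operatorname{dist}(\cdot,F_i)\le a'$. The sets $X_0,\dots,X_j$ partition $X$, and $x^i\in X_i$.

Let $V$ be the orthonormal factor in the QR factorization of $[x^1-x^0,\dots,x^j-x^0]$. The triangular factor has diagonal entries greater than $a$, so
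$$\|MV\|_F\le\sqrt L\,\gamma\Lambda\le\mu.$$

*Step 2: constraints on the rows of $V$.* Fix a coordinate $\ell$. Suppose that the points vanishing at $\ell$ meet exactly the parts with indices $i_0<\dots<i_s$, and put $s_\ell=s$. If no point vanishes at $\ell$, put $s_\ell=0$. Choose points $z^t\in X_{i_t}$ vanishing at $\ell$, by a rule that depends only on the set of points vanishing there.

For $1\le t\le s$, let $b^t\in\mathbb R^j$ be $V^T(z^t-z^0)$ with all entries after the $i_t$th set to zero. Both $z^t$ and $z^0$ are within $a'$ of $F_{i_t}$, so

$$z^t-z^0=Vb^t+g(z^t,z^0),\qquad\|g(z^t,z^0)\|\le2a'. \tag{10}$$

Moreover, $z^t$ is farther than $a$ from $F_{i_t-1}$, while $z^0$ is within $a'$ of it. So entry $i_t$ of $b^t$ has modulus at least $a-2a'\ge a/2$. Rows $i_1,\dots,i_s$ of $[b^1,\dots,b^s]$ therefore form a triangular matrix of the kind considered above. It follows that $[b^1,\dots,b^s]$ has least singular value at least $1/\Lambda$.

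Let $W_\ell$ be the orthogonal complement of $b^1,\dots,b^s$. It has dimension $j-s_\ell$, and at most $H$ distinct subspaces occur. Coordinate $\ell$ of (10) reads $\langle V_\ell,b^t\rangle=-g(z^t,z^0)_\ell$. Hence
$$\operatorname{dist}(V_\ell,W_\ell)^2\le\Lambda^2\sum_tg(z^t,z^0)_\ell^2.$$
There are at most $(L+1)^2\le4L^2$ pairs of points. Summing over $\ell$ gives
$$\sum_\ell\operatorname{dist}(V_\ell,W_\ell)^2\le(4L\Lambda a')^2\le\mu^2.$$

*Step 3: counting.* Lemma 8 now forces $\sum_\ell(j-s_\ell)>j(n-\vartheta'N)$, that is, $\sum_\ell s_\ell<j(N-n+\vartheta'N)$. Finally,
$$\operatorname{wt}(X)=\sum_{i=0}^j\operatorname{wt}(X_i)+\sum_\ell s_\ell,\qquad|X|-1=\sum_{i=0}^j(|X_i|-1)+j.$$
The induction hypothesis applied to each $X_i$ gives (9). ∎

*Proof of Proposition 2.* Take a nonzero $h\in\ker A$ supported in $[n+1]$. Split $[n+1]$ into sets $P_0,\dots,P_L$, each of size at least $\lfloor(n+1)/(L+1)\rfloor$. Let $z$ equal $ih$ on $P_i$ and zero outside $[n+1]$. The vectors $z-ih$, $0\le i\le L$, are distinct and have the same image under $A$. The $i$th vanishes on $P_i$, so all are $k$-sparse. For small $e_0$, no $L$ balls of radius $\xi e_0$ cover them. ∎

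### A.3 Proofs for Block Lists

*Proof of Lemma 4.* Let $w_{pi}=1/E_{pi}$, where the $E_{pi}$ are independent standard exponential variables. The event $(p,i)\in I(s,\sigma)$ says that $E_{pi}/(\alpha^2s)\le E_{pj}/\sigma_{ij}$ for all $j\ne i$. Its probability is $\alpha^2s/(\alpha^2s+\sum_{j\ne i}\sigma_{ij})$. By convexity and $\alpha^2s\le2\le\eta\delta D$,
$$\sum_{i=1}^D\operatorname{Prob}\big((p,i)\in I(s,\sigma)\big)\ge\frac{D\alpha^2s}{\alpha^2s+(1-8\eta)\delta D}\ge\frac{\alpha^2s}{(1-7\eta)\delta}.$$

The number of profiles does not depend on $d$, and $(1-4\eta)\delta d\le b\le d$ for large $d$. By the law of large numbers in $p$, we can therefore fix weights such that every profile satisfies
$$|I(s,\sigma)|\ge\frac{b\alpha^2s}{(1-7\eta)\delta}-\varepsilon b\ge(1+\eta)sd-\varepsilon d\ge(s-\varepsilon)d+\eta\varepsilon d.$$

Now give the $G_{pi}$ i.i.d. $\mathcal N(0,1/d)$ entries. With $k'=\lfloor(s-\varepsilon)d\rfloor\le2d$, we have
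$$L_0|I(s,\sigma)|-(L_0+1)k'\ge L_0\eta\varepsilon d-2d\ge d.$$
So Theorem 7 applies in dimension $d$, with $M_0=0$, $K=D$ and $\vartheta=1$, to the matrix with rows $G_{pi}$, $(p,i)\in I(s,\sigma)$. With probability at least $1-Pe^{-d}>0$, all these matrices have the $(k',L_0,\gamma')$ list property for some $\gamma'>0$. Take $\gamma_0=\gamma'/\sqrt{Db}$. ∎

*Proof of Theorem 5.* We first bound the size and cost. Let $\zeta,\zeta'\in Y$ and $(p,i)\in I(s,\sigma)$. Subtracting the two instances of (7) and using (6) gives
$$|\langle G_{pi},\zeta-\zeta'\rangle|\le2Dr(\alpha^2\nu_ts)^q=2D\alpha^q\,r(\nu_{t+1}s)^q\le\gamma_0\,r(\nu_{t+1}s)^q.$$
By Lemma 4, each subset added in Step 2 has at most $L_0$ points. Hence $|\mathcal L_v^t|\le L^{(t)}$.

The set $Y$ is a union of at most $2^d$ polyhedra. A maximal separated subset can be built one point at a time, by solving boundedly many systems of linear inequalities in $d$ variables, for instance by Fourier–Motzkin elimination. The cost is $O(1)$ per block.

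We turn to accuracy. Put $e=y^{(1)}-A_1x$. Call a block $v$ an *outlier* if $\|x_v-u_v\|_\infty>r$, and call $g\in[m]$ *noisy* if $\max_p|e_{g,p}|>cr$. There are at most $\beta m$ of each. Call $v$ *exposed* if some $v_{ij}$, including $v_{ii}=v$, is an outlier, or if some $\pi_i^{-1}v$ is noisy. At most $(D^2+D)\beta m\le\theta m/2$ blocks are exposed.

Let $s_v$ be the least multiple of $\varepsilon$ with $\|x_v\|_0\le(s_v-\varepsilon)d$. Then $\varepsilon\le s_v\le2$, and the mean of $s_v$ is at most $\rho\delta+2\varepsilon$.

For an outlier set $\sigma_v^t=0$. For any other block, let $\sigma_v^t$ be the least positive multiple of $\varepsilon$ with
$$\min_{\zeta\in\mathcal L_v^t}\|x_v-\zeta\|_\infty\le r(\nu_t\sigma_v^t)^q.$$
Since $u_v\in\mathcal L_v^t$ and $\nu_t\ge1/5$, we always have $\sigma_v^t\le6$. Also $\sigma_v^0\le\varepsilon$. We show by induction that

$$\frac1m\sum_v\sigma_v^t\le\rho\delta+3\varepsilon. \tag{11}$$

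Assume (11) for some $t<T$. Call $v$ *crowded* if $(Q\sigma^t)_v>\rho\delta+4\varepsilon=(1-8\eta)\delta$. By the mixing property, $Q\sigma^t$ is within $6\sqrt m\cdot\varepsilon\sqrt\theta/9$ of the constant vector equal to the mean of $\sigma^t$. So at most $\theta m/2$ blocks are crowded.

Let $v$ be neither exposed nor crowded. Then $s=s_v$ and $\sigma_{ij}=\sigma^t_{v_{ij}}$ form a profile. Let $z_{ij}$ be the element of $\mathcal L^t_{v_{ij}}$ nearest to $x_{v_{ij}}$ in $\ell_\infty$.

Lemma 4 is unaffected if the $G_{pi}$ and $\gamma_0$ are multiplied by a common factor. We take this scaling, made before the choice of $q$ in (6), to be such that $\|G_{pi}\|_1\le1$. For $\zeta=x_v$, the left side of (7) is then at most
$$cr+\sum_{j\ne i}r(\nu_tw_{pj}\sigma_{ij})^q.$$
By (6), $c\le(\nu_tw_{pj}\sigma_{ij})^q$ for each $j\ne i$. So (7) holds and $x_v\in Y$. Maximality in Step 2 now gives $\sigma_v^{t+1}\le s_v$.

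The remaining blocks number at most $\theta m$. They contribute at most $6\theta\le\varepsilon$ to the mean, which proves (11) for $t+1$.

In the last round we obtain $\sigma_v^T\le s_v\le2$ on a set of at least $(1-\theta)m$ blocks, none of them outliers. For these blocks the error is at most $r(2\nu_T)^q\le2^{-q}r\le\iota R/\sqrt N$. ∎

### A.4 Proofs for the Halving Step

*Proof of Theorem 6.* The matrix $E=A_2^TA_2-I$ has a one for each ordered pair of distinct coordinates that share a row of $A_2$, and zeros elsewhere. Every label is used equally often. So the entries of $E$ between blocks $v$ and $v'$ sum to
$$\omega(\omega-1)\frac d\omega\,Q'_{vv'}\le\omega d\,Q'_{vv'}.$$
The entries of $Z$ have modulus at most $\tau$, so each entry of $M_{vv'}$ has modulus at most $\omega Q'_{vv'}$. Hence $\|M_{vv'}\|_F\le\kappa Q'_{vv'}$, and bounding row sums gives $\|M\|\le\kappa$.

By Lemma 9, $\Pi$ has rank at most $2\kappa^2/\theta^2$. The grid in Step 3 thus has $O(1)$ points, which gives the claims on output size and cost. Furthermore $M\succeq-\theta I-\kappa\Pi$, so for every $a$,

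$$\|Za\|^2=\|A_2Za\|^2-\tau^2d\,a^TMa\le\|A_2Za\|^2+\tau^2d\big(\theta\|a\|^2+\kappa\|\Pi a\|^2\big). \tag{12}$$

*Step 1: the clipping level.* Let $h=x-u$ and $n_\tau=\#\{\ell:|h_\ell|>\tau\}$. The $J$ levels grow by factors of two, so $\sum_\tau\tau^2n_\tau\le\frac43\|h\|^2$. Fix a level with $\tau^2n_\tau\le\iota^2R^2$. By the definitions of $\tau$ and $\theta$, we also have
$$n_\tau\le\theta_0N,\qquad\theta\tau^2N\le\iota^2R^2.$$

Put $h^\flat=\operatorname{clip}_\tau h$. At most $n_\tau$ rows of $A_2$ contain a clipped coordinate. On those rows, $\bar y$ and $A_2h^\flat$ differ by at most $2\omega\tau$. On every other row, $A_2h=A_2h^\flat\in[-\omega\tau,\omega\tau]$, so they differ by at most the noise in that row. Since $c\le\iota$,
$$\|\bar y-A_2h^\flat\|\le(1+2\omega)\iota R.$$

*Step 2: selection.* Let $a^*$ be the zero–one vector that selects the accurate candidate of Theorem 5 in each block that has one, and nothing in the other blocks. Then $\|a^*\|^2\le m$. Clipping is $1$-Lipschitz, so
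$$\|Za^*-h^\flat\|\le\iota R+\tau\sqrt{\theta N}\le2\iota R.$$
As $\|A_2\|=\sqrt\omega$, it follows that $\|A_2Za^*-\bar y\|\le5\omega\iota R$.

Take the grid point $a_0$ nearest to $\Pi a^*$. Then
$$F(\hat a)\le F(a^*)\le25\omega^2\iota^2R^2+2\theta\tau^2N\le27\omega^2\iota^2R^2.$$
Apply (12) to $\hat a-a^*$ and use the triangle inequality. This gives $\|Z(\hat a-a^*)\|\le F(\hat a)^{1/2}+F(a^*)^{1/2}\le11\omega\iota R$, and so
$$\|Z\hat a-h^\flat\|\le13\omega\iota R.$$

*Step 3: correction.* Write $x-z=f+g$, with $f=h-h^\flat$ and $g=h^\flat-Z\hat a$. The vector $f$ has at most $\lfloor\theta_0N\rfloor$ nonzeros, and $\|f\|\le R$. IHT receives $A_3f$ plus an error of norm at most $3\omega\|g\|+\iota R$. By (5) and $2^{-q}\le\iota$,
$$\|x-z-\hat f\|\le(1+15\omega)\|g\|+6\iota R\le214\,\omega^2\iota R\le R/4.$$
Since $x$ is $k$-sparse, applying $H_k$ at most doubles this error. ∎

### A.5 Proofs for List Pursuit

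*Proof of Theorem 1.* Assume first (4), and work on the events described in (F1) and Section 3. We show by induction that $|\mathcal X^l|\le L$ and that each $x\in\mathcal S(y,e_0)$ is within $R_l$ of $\mathcal X^l$. For $l=0$ this follows from (8).

Suppose the algorithm does not stop at iteration $l$, so that $e_0\le cR'$. Let $x\in\mathcal S(y,e_0)$. If $R\ge2R'$ and $\|x-u\|\le R$, then
$$\big\|y-\tfrac c6\Gamma u-A_0x\big\|=\big\|y-Ax+\tfrac c6\Gamma(x-u)\big\|\le e_0+\tfrac c2R\le cR.$$
Theorem 6 therefore applies to each pass of Step 2, and the last pass produces a vector within $R'$ of $x$. Its residual is at most $K_1R'+e_0\le2K_1R'$, so it survives Step 3. After Step 4, $x$ is within $R'+R_l/4\le R_{l+1}$ of $\mathcal X^{l+1}$.

The points of $\mathcal X^{l+1}$ are $k$-sparse and more than $R_l/4$ apart. Their images have diameter at most $4K_1R'\le\gamma R_l/4$. The list property gives $|\mathcal X^{l+1}|\le L$, which completes the induction.

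At termination $R_l<2^{j_0}e_0/c$, which is (3). Termination occurs after $O(\log(2+\|y\|/e_0))$ iterations, each making $O(1)$ calls to Algorithm 2. Dividing $A$ by $K_1$, and rescaling the input accordingly, gives $\|A\|\le1$ and $\xi=2^{j_0}K_1/c$.

It remains to remove assumption (4). Choose $\delta'<\delta$ and $\rho'<L/(L+1)$ with $\rho'\delta'>\rho\delta$, and take the block length $d$ for $(\delta',\rho')$. Let $N'=d\lceil\sqrt{N/d}\,\rceil^2$. Then $N'/N\to1$, so (4) eventually holds for $(N',\delta',\rho')$. Build the $n\times N'$ matrix, keep its first $N$ columns, and restrict the outputs to the first $N$ coordinates. This preserves sparsity, the norm bound and (3). ∎

*Proof of Corollary 3.* (i) Assume $y\ne0$, and let $e^*\le\|y\|$ be the minimum in (1). Run the algorithm with $e_0=2^{-i}\|y\|$ for $0\le i\le l$, and keep the output with least residual. The smallest of these levels that is at least $e^*$ is at most $2e^*+2^{-l}\|y\|$. At that level, (3) and $\|A\|\le1$ give an output with residual at most $(1+\xi)e_0$.

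(ii) Letting $e_0\to0$ in (3) bounds the number of solutions by $L$. The case $y=0$ then shows that any $k$ columns of $A$ are independent. Given a nonzero solution $x$, take $e_0=\nu_{\min}(x)\|y\|/(2\xi)$. Since $\|y\|\le\|x\|$, some output $\hat x$ satisfies $\|x-\hat x\|<\min_{x_i\ne0}|x_i|$. Its support contains that of $x$, so least squares on this support returns $x$.

(iii) Apply (3) with $L=1$ to the data $A(x+\hat x)/2$. This gives
$$\|x-\hat x\|\le\xi\|A(x-\hat x)\|\le\xi\big(\|e\|+\|y-A\hat x\|\big).$$
Now use (i), with $e^*\le\|e\|$ and $\|y\|\le\|x\|+\|e\|$.

(iv) Let $y=A(f+x+g)=Ax+Ag$. Then $x\in\mathcal S(y,e_0)$. Subtract each output of the algorithm from $f+x+g$. ∎
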